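\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\e}{\epsilon}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\err}{Err}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{Sample-Optimal Sparse Fourier Transform\\ for Every Sparsity in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $C$-approximate $\ell_2/\ell_2$ sparse recovery is possible from
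$O(k+k\log(2N/k)/\log C)$ non-adaptive Fourier samples, for every sparsity $k\le N$, every $C>1$ and
every constant dimension, in time near-linear in the number of samples. For all $k$ and all $C\ge2$
this is optimal up to a constant factor, even among adaptive algorithms. In particular,
$O(k\log(2N/k))$ samples give a constant factor approximation, and $O(k)$ samples give an
$N^{\delta}$-approximation for any fixed $\delta>0$. The best earlier bound for worst case signals was
$O(k\log N)$.

In one dimension, for constant $C$ and polynomial signal to noise ratio, the algorithm performs
$O(k\log(2N/k)\log k+k\log^{1+\tau}N)$ arithmetic operations for any fixed $\tau>0$. The fastest
earlier algorithm with $O(k\log N)$ samples took $O(k\log^{4+\tau}N)$ time. The main new tool is a
hashing scheme whose filters are learned from the samples. It behaves like hashing without leakage,
yet costs only $O(1)$ samples per bucket.
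\end{abstract}

\section{Introduction}

Many signals are described well by a few of their Fourier coefficients. For such signals one would
like to compute the Discrete Fourier Transform (DFT) without reading the whole input, and to spend
little time on each value that is read. Two lines of work have pursued this goal.
\begin{itemize}
\item {\em Compressive sensing} \cite{CT06,RV08,HR16} concentrates on the number of samples. It
typically draws them independently at random and decodes in time polynomial in the signal length $N$.
\item Work on the {\em Sparse Fourier Transform} \cite{GMS05,HIKP12,IKP14,IK14,Kap16,Kap17} uses
structured samples to hash the coefficients into buckets, which often permits decoding in time
near-linear in the sparsity $k$.
\end{itemize}
As in \cite{IK14}, we let $x\in\CC^N$ be the approximately sparse vector and take samples of its
$d$-dimensional transform $\hat x$. The $\ell_2/\ell_2$ guarantee with approximation factor $C$ asks
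for a vector $z$ that, with constant probability, satisfies
\begin{equation}\label{eq:l2l2}
\|x-z\|_2\le C\cdot\err_k(x),\qquad\text{where }\err_k(x)=\min_{k\text{-sparse }x'}\|x-x'\|_2 .
\end{equation}
Figure~\ref{fig:table} lists the main known bounds.

\begin{figure}[h!]
\begin{center}\small
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Time & Samples & Dimension\\
\hline\hline
\cite{HR16} & $N^{O(1)}$ & $k\log^2k\log N$ & any\\
\cite{NSW19} & $N\log^{O(1)}N$ & $k\log k\log N$ & any\\
\cite{CL26} & $(k\log N)^{O(1)}$ & $k\log k\log N$ & any\\
\cite{HIKP12} & $k\log N\log(N/k)$ & $k\log N\log(N/k)$ & $1$\\
\cite{IKP14} & $k\log^2N(\log\log N)^{O(1)}$ & $k\log N(\log\log N)^{O(1)}$ & $1$\\
\cite{IK14} & $N\log^3N$ & $k\log N$ & constant\\
\cite{Kap16} & $k\log^{d+3}N$ & $k\log N\log\log N$ & constant\\
\cite{Kap17} & $k\log^{4+\tau}N$ & $k\log N$ & $1$\\
\hline
This paper & $k\log k\log(N/k)+k\log^{1+\tau}N$ & $k\log(N/k)$ & $1$\\
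This paper & $k\log^{O(d)}N$ & $k\log(N/k)$ & constant\\
\hline
\cite{DIPW10} & lower bound & $\Omega(k\log(N/k))$ & any\\
\hline
\end{tabular}
\end{center}
\caption{Bounds for worst case signals, up to constant factors, for constant $C$, $k\le N/2$ and
polynomial signal to noise ratio. Here $\tau>0$ is an arbitrary constant.}\label{fig:table}
\end{figure}

Indyk and Kapralov \cite{IK14} reached $O(k\log N)$ samples, which meets the lower bound when
$k\le N^{1-\delta}$ and $C$ is constant. Outside this range the sample complexity has remained open.
When $k\ge N/\log N$, no earlier bound in the table improves on reading the entire signal. This includes
the natural case in which a small constant fraction of the coefficients is significant. When $C$ is
large, the lower bound drops to $\Omega(k\log(N/k)/\log C)$ \cite{PW12}, but the upper bounds do not.
To our knowledge, recovery from $O(k)$ samples was known only without a noise guarantee (Prony's
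method), for random supports \cite{GHIKPS13,PR13}, or when the support is given \cite{Kap17}.

There has also been a gap in running time. The algorithm of \cite{HIKP12} takes $O(k\log^2N)$ time and
is a factor $\log N$ from optimal in samples. The algorithm of \cite{Kap17} saves this factor and loses
more than $\log^2N$ in time.

\paragraph{Our results}
We determine the sample complexity in every constant dimension. Given $k$, $C>1$ and $R^*\ge2$, our
algorithm (Theorem~\ref{thm:main}) takes
\begin{equation}\label{eq:samples}
m=O\Big(k+\frac{k\log(2N/k)}{\log C}\Big)
\end{equation}
non-adaptive samples. With probability $9/10$ it returns an $O(k)$-sparse $z$ with
\begin{equation}\label{eq:guarantee}
\|x-z\|_2\le C\cdot\max\{\err_k(x),\ \|x\|_2/R^*\}.
\end{equation}
This is \eqref{eq:l2l2} whenever the signal to noise ratio $\|x\|_2/\err_k(x)$ is at most $R^*$. The
usual assumption is $R^*=N^{O(1)}$. Here $R^*$ affects only the running time, and the sample set does
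not depend on it. In contrast to \cite{IK14,Kap16,Kap17}, no estimate of $\err_k(x)$ is needed.

The bound \eqref{eq:samples} is optimal for all $k$ and all $C\ge2$, even for adaptive algorithms
(Theorem~\ref{thm:lower}). For $C=1+\e$ with $\sqrt{k\log N/N}<\e\le1$ it matches the non-adaptive lower
bound $\Omega(\frac k\e\log\frac Nk)$ of \cite{PW11}. At one end of the range, a signal with $\alpha N$
significant coefficients can be recovered from an $O(\alpha\log(2/\alpha))$ fraction of its samples. At
the other end, $O(k)$ samples recover any $k$-sparse signal in the presence of inverse polynomial noise.

For $d=1$, constant $C$ and $R^*=N^{O(1)}$, the algorithm computes DFTs of total length $O(m)$ and
performs $O(k\log^{1+\tau}N)$ further operations. With the ordinary FFT the total is $O(k\log^2N)$ for
all $k$, and $o(k\log^2N)$ for $k=N^{o(1)}$. A recent preprint \cite{OAI26} computes a DFT of any length
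$t$ in $O(t(\log t)^{1-10^{-13}})$ exact arithmetic operations. With that routine our bound becomes
$O(k(\log N)^{2-10^{-13}})$ for all $k$. A faster DFT cannot help \cite{HIKP12} in this way, because its
running time equals the number of samples it reads.

Our constants depend on $d$, and our time bounds count exact arithmetic operations; we do not analyze
rounding inside the algorithm. The question from \cite{HIKP12} of whether $O(k\log N)$ time is possible
remains open, although up to a factor $\log^\tau N$ it is now reduced to the cost of the dense DFT.

\paragraph{Our techniques}
With arbitrary linear measurements the optimal bound has a simple proof \cite{GLPS10}. One hashes into
$B=O(k)$ buckets, recovers most of the large coefficients, subtracts them, and continues with fewer
buckets. With Fourier measurements the buckets are formed by a filter, and a filter that uses $O(B)$
samples leaks: one huge coefficient can drown many other buckets. Earlier work either suppresses the
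leakage with a filter that is $\log N$ times longer \cite{HIKP12}, or removes it gradually by revisiting
about $\log N$ hashings \cite{IK14,Kap16,Kap17}.

We remove the leakage within a single hashing, in two steps. First, we show that for most large
coefficients $f$ there {\em exists} a short filter of nearly minimal norm that passes $f$ and vanishes
exactly at all other large coefficients nearby. Their magnitudes are then irrelevant. The difficulty is
that the hashing is only approximately pairwise independent, so some coefficients form tight clusters on
which interpolation is badly conditioned. A dimension count shows that $t$ clustered points can spoil
only $O(t)$ others, however they are arranged.

This filter depends on the unknown support. The second step is that the algorithm does not have to find
it. Any filter of small norm whose output looks like a single frequency gives almost the same answer,
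because the two filters commute. Such a filter can be found by least squares. The estimator is a
regularized form of the APES method \cite{LS96}, and the commutation argument comes from the theory of
adaptive denoising developed by Nemirovski and coauthors \cite{GN97,JN09,HJNO18}. There the filter
reproduces a whole sum of harmonics, at a cost that grows with their number. Our first step provides
isolating filters whose cost is a constant independent of $k$.

Two more ideas make this fast. A fixed filter first splits the problem into subproblems of size
$O(\log R)$ per dimension, where $R$ is the current signal to noise ratio. Next, we run the algorithm
several times with decreasing approximation factors, much as \cite{IKP14} reduces $R$ in stages. Early
passes have large subproblems but use few samples. Late passes use most of the samples but have small
subproblems.

\paragraph{Organization}
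Section~\ref{sec:prelim} fixes notation and states three standard tools. Section~\ref{sec:filter}
constructs the fixed and the learned filters, and Section~\ref{sec:algo} describes the algorithm.
Section~\ref{sec:isolated} shows that most coefficients can be isolated and measured.
Section~\ref{sec:main} proves the upper bound and Section~\ref{sec:lower} the lower bound. Routine
proofs are collected in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

Signals are indexed by $\Z_n^d$, where $n$ is a prime power (for example a power of $2$) and $N=n^d$.
The dimension $d$ and a number $\tau\in(0,1)$ are fixed. Constants hidden in $O(\cdot)$ and $\lesssim$
may depend on them, and $\log$ is to base $2$. Arithmetic on complex numbers, comparisons, $\exp$,
$\arg$ and rounding to $O(\log N)$-bit integers have unit cost.

Let $\ee(t)=\exp(2\pi\ii t)$ and $\chi_f(t)=\ee(\ip ft/n)$. With the unitary normalization of $\hat x$,
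a sample is a value of
\[
y(t)=\sqrt N\,\hat x_{-t}=\sum_{f\in\Z_n^d}x_f\chi_f(t).
\]
For $\xi$ in the torus $\T^d=(\R/\Z)^d$, we write $|\xi|$ for its $\ell_\infty$ distance from $0$. Let
$Q_r=\{-r,\dots,r\}^d$, and let $\|v\|_{(r)}$ be the root mean square of a sequence $v$ over $Q_r$. A
trigonometric polynomial of degree $r$ is a function $P(\xi)=\sum_{j\in Q_r}u_j\ee(\ip\xi j)$. Its
coefficients act on sequences by $(u\star v)(i)=\sum_ju_jv(i+j)$. This operation multiplies the sequence
$\ee(\ip\xi i)$ by $P(\xi)$, and any two such operations commute.

\begin{definition}
Let $E>0$ and $R\ge2$. A vector $x$ is {\em $(k,E,R)$-bounded} if $\err_k(x)\le E$ and $\|x\|_2\le RE$.
\end{definition}
The algorithm will know $k$ and $R$, but not $E$. We write approximation factors as $e^\e$ and put
\[
m(k,\e)=k+\frac k\e\log\frac{2N}k .
\]

A {\em hashing} is an invertible $d\times d$ matrix $\Sigma$ over $\Z_n$. It places $f$ at the point
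$\theta_f=\Sigma f/n\in\T^d$. The next lemma is a version of \cite[Lemma~3.2]{IK14}.
\begin{lemma}\label{lm:hash}
Let $f\ne f'$ and let $\Sigma$ be a uniformly random hashing. Then
$\Pr[|\theta_f-\theta_{f'}|\le t]\le2(3t)^d$ for all $t\ge0$. Consequently
$\expect\min\{1,(b|\theta_f-\theta_{f'}|)^{-2d}\}\lesssim b^{-d}$ for all $b\ge1$.
\end{lemma}

Let $b$ be a power of $2$ and $B=b^d$. For $a\in\Z_n^d$, the {\em snapshot} $(\Sigma,a)$ consists of the
$O(B)$ samples
\begin{equation}\label{eq:snapshot}
y_{\Sigma,a}(j)=y(a+\Sigma^Tj)=\sum_fx_f\chi_f(a)\,\ee(\ip{\theta_f}j),\qquad j\in Q_{(3d+7)b}.
\end{equation}
To obtain a snapshot of a residual $x-z$ we subtract a snapshot of $z$, computed by a non-equispaced
FFT (cf.\ \cite{DR93}).
\begin{lemma}\label{lm:nufft}
Let $z$ be $k$-sparse and $q\ge2$. A snapshot of $z$ can be computed with error at most $2^{-q}\|z\|_1$
per entry using one DFT of size $O(B)$ and $(k+B)q^{O(d)}$ further operations. For $d=1$,
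$O((k+B)\log^2q)$ further operations suffice.
\end{lemma}

We locate coefficients by a variant of the $t$-ary search of \cite{HIKP12}. Let
$\alpha\in\frac1n\Z/\Z$ be unknown. A {\em query} is an integer $\beta$, and its answer is a point of
$\T$. We say that the answers have {\em quality} $\rho$ if the following holds. Given its query, each
answer is {\em reliable} with probability at least $1-1/\rho$. The pairs (query, reliability) are
independent of one another. A reliable answer is within $1/\rho$ of $\beta\alpha$, and the other answers
are arbitrary.
\begin{lemma}\label{lm:search}
Let $\rho\ge10^4$, $\ell\ge1$ and $0<w\le1/\rho$, with $2nw\le2^\ell$. One can draw
$O(1+\ell/\log\rho)$ independent queries, knowing only $n,\rho,\ell,w$, so that the following holds.
From a point within $w$ of $\alpha$ and answers of quality $\rho$, one can find $\alpha$ with probability
at least $1-\rho^{-3}$, in time $O(\ell^\tau)$ per query.
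\end{lemma}
The three lemmas are proved in Appendix~\ref{app}.

\section{Filter construction and properties}\label{sec:filter}

Fix $b$ and $R$. Let $F$ be the least power of $2$ with $F\ge\max\{2,d,\log R\}$, and set
\[
(h,D,s)=\begin{cases}(b/F,\ b/(16F),\ 16F)&\text{if }b\ge16F,\\ (1,\ 1,\ b)&\text{otherwise,}\end{cases}
\qquad\qquad r=(d+2)s .
\]
In both cases $Ds=b$, $hs\le16b$ and $s\lesssim\log R$. The points $c\in(\frac1h\Z/\Z)^d$ are called
{\em centers}, and $\theta$ is {\em near} $c$ if $|\theta-c|<4/h$. Since either $8D/h=1/2$ or $D=1$,
\begin{equation}\label{eq:dilate}
|D\theta-D\theta'|=D|\theta-\theta'|\qquad\text{whenever $\theta$ and $\theta'$ are near the same center.}
\end{equation}

\paragraph{The fixed filter}
The first filter is of the type used in \cite{IKP14,Kap17}. It does not isolate coefficients, and its
only purpose is to make the subproblems small.
\begin{lemma}\label{lm:filter}
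There is a trigonometric polynomial $G(\xi)=\sum_{j\in Q_b}g_j\ee(\ip\xi j)$ with values in $[0,1]$ such
that
\begin{enumerate}
\item $G(\xi)\ge2^{-d}$ if $|\xi|\le1/h$;
\item $G(\xi)\le(h|\xi|)^{-F}$ if $|\xi|\ge4/h$.
\end{enumerate}
A value of $G$ can be computed in time $O(s\log s)$, and all coefficients with one DFT of size $2b$ and
$O(Bs\log s)$ further operations.
\end{lemma}
The proof is in Appendix~\ref{app}. The {\em bucket} of a snapshot at a center $c$ is the sequence
\begin{equation}\label{eq:bucket}
v_c(i)=\sum_{j\in Q_b}g_j\,\ee(-\ip cj)\,y_{\Sigma,a}(Di+j)
=\sum_fx_f\chi_f(a)\,G(\theta_f-c)\,\ee(\ip{D\theta_f}i),\qquad i\in Q_{3r}.
\end{equation}
For a fixed $i$, we get the values at all centers by folding $j$ modulo $h$ and applying a DFT of size
$h^d$. All buckets together therefore cost $O(Bs^d)$ operations and DFTs of total size $O(B)$. By
Parseval's identity $\sum_j|g_j|\lesssim\sqrt B$. So errors of at most $E/B$ in the snapshot change each
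$v_c(i)$ by $O(E/\sqrt B)$.

\paragraph{The learned filter}
From now on a {\em filter} is a vector $w\in\CC^{Q_r}$ with $\sum_jw_j=1$, and its {\em cost} is
$s^d\|w\|_2^2$. By Cauchy--Schwarz, a filter of cost $O(1)$ satisfies
\begin{equation}\label{eq:cs}
\|w\|_1\lesssim1,\qquad\text{and}\qquad|(w\star\phi)(i)|\lesssim\|\phi\|_{(2r)}
\quad\text{for all sequences $\phi$ and all }i\in Q_r .
\end{equation}
We write affine functions as $q(i)=q_0+\ip{q_1}i/s$, with $q_0\in\CC$ and $q_1\in\CC^d$. Given a sequence
$v$ on $Q_{3r}$, put
\[
\res(w)=\min_{q\text{ affine}}\|w\star v-q\|_{(2r)},\qquad
w_\lambda=\operatorname*{arg\,min}_{\text{filters }w}\ \big(\res(w)^2+\lambda s^d\|w\|_2^2\big).
\]
Call $\lambda>0$ {\em safe} if $w_\lambda$ has cost at most $17$. Comparing $w_\lambda$ with any filter
$u$ of cost at most $16$ gives
\begin{equation}\label{eq:safe}
\res(w_\lambda)^2\le\res(u)^2+16\lambda,\qquad\text{and every }\lambda\ge\res(u)^2\text{ is safe.}
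\end{equation}
Taking $u$ to be constant shows that $\lambda_0=2^d\|v\|_{(3r)}^2$ is safe.

The procedure $\textsc{Fit}(v)$ works as follows. Let $J=\lceil\log(R^2B)\rceil$. By binary search it
finds $j\in\{0,\dots,J\}$ such that $\lambda=2^{-j}\lambda_0$ is safe and either $j=J$ or $\lambda/2$ is
not safe. It returns the coefficients $(q_0,q_1)$ of the affine function attaining $\res(w_\lambda)$. If
$v=0$ it returns $0$. The next lemma says that \textsc{Fit} does as well as any filter of small cost.

\begin{lemma}\label{lm:fit}
Let $v(i)=A\,\ee(\ip\xi i)+v'(i)$, where $\xi\in\R^d$ and $\kappa=s\|\xi\|_\infty\le1$. Suppose that
$2^{-J/2}\|v\|_{(3r)}\le\nu$ and that some filter $u$ of cost at most $16$ has
$\|u\star v'\|_{(2r)}\le\nu$. Then for some $A'$ with $|A'-A|\lesssim\kappa|A|$, the output of
$\textsc{Fit}(v)$ satisfies
\[
|q_0-A'|+\|q_1-2\pi\ii A's\xi\|_\infty\lesssim\kappa^2|A|+\nu .
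\]
On any input \textsc{Fit} takes time $O(s^{3d}\log J)$, and time $O(s\log^2s\log J)$ if $d=1$.
\end{lemma}
\begin{proof}
Let $\zeta=\kappa^2|A|+\nu$. For a filter $w$ of cost $O(1)$, put $A_w=A\sum_jw_j\ee(\ip\xi j)$ and
$p_w(i)=A_w(1+2\pi\ii\ip\xi i)$. By \eqref{eq:cs} and Taylor expansion, $|A_w-A|\lesssim\kappa|A|$ and
\begin{equation}\label{eq:taylor}
w\star v=p_w+w\star v'+O(\kappa^2|A|)\qquad\text{on }Q_{2r}.
\end{equation}
Taking $w=u$ gives $\res(u)\lesssim\zeta$. By \eqref{eq:safe} the chosen $\lambda$ is at most
$2\res(u)^2+2^{-J}\lambda_0\lesssim\zeta^2$. Hence $w=w_\lambda$ has cost at most $17$ and
$\res(w)\lesssim\zeta$. Let $q$ be the output, and let $\Delta=q-p_w$, an affine function with
coefficients $(\Delta_0,\Delta_1)$. By \eqref{eq:taylor}, $\|\Delta-w\star v'\|_{(2r)}\lesssim\zeta$.

The two filters commute, so
\[
u\star\Delta=u\star(\Delta-w\star v')+w\star(u\star v').
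\]
By \eqref{eq:cs}, both terms on the right are $O(\zeta)$ at every point of $Q_r$. On the other hand,
\[
(u\star\Delta)(i)=\Delta_0+\ip{\Delta_1}i/s+\sum_ju_j\ip{\Delta_1}j/s .
\]
Comparing $i=0$ with $s$ times each standard basis vector gives $\|\Delta_1\|_\infty\lesssim\zeta$. Then
$i=0$ and $\|u\|_1\lesssim1$ give $|\Delta_0|\lesssim\zeta$. This is the claim, with $A'=A_w$. The
running time is verified in Appendix~\ref{app}.
\end{proof}

\section{The algorithm}\label{sec:algo}

The algorithm uses two small constants that depend only on $d$: the constant $\kappa_0$ of
Lemma~\ref{lm:measure}, and a constant $\gamma_0\le2^{-20}$ chosen in Lemma~\ref{lm:round}. We write
$H_k(z)$ for $z$ restricted to its $k$ largest entries, and we put $W=\log(4NR^*)$. When a procedure is
called on a residual $x-z$, its snapshots are computed from those of $x$ by Lemma~\ref{lm:nufft}, with
$q$ a large constant multiple of $W$. All hashings and shifts are drawn uniformly and independently.

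\begin{algorithm}[H]
\caption{The outer loops}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{SparseFFT}{$\hat x,k,C,R^*$}
\State $\ell\gets\log(2N/k)$,\quad $\e\gets\min\{\ln C,\ell\}$,\quad $\bar\e\gets\max\{\e,1\}$
\State {\bf if} $4k>\min\{1,\e\}N$ {\bf then} read all of $\hat x$ and {\bf return} $H_k(x)$\label{ln:dense}
\State $I\gets\lceil\log(\ell/\bar\e)\rceil$,\quad $z\gets0$,\quad $R\gets R^*$
\For{$i=I$ down to $1$}
\State $z\gets H_k\big(z+\textsc{Pass}(x-z,\ 2k,\ 2^i\bar\e,\ R,\ \gamma_0/(i+1)^2)\big)$
\State $R\gets3\exp(2^i\bar\e)$
\EndFor
\State {\bf return} $z+\textsc{Pass}(x-z,2k,\e,R,\gamma_0)$\Comment{Pass number $0$}
\EndProcedure
\Procedure{Pass}{$x,k,\e,R,\gamma$}
\State $z\gets0$
\While{$k\ge1$}\Comment{Each iteration is a {\em round}}
\State $\e\gets\e/2$
\State $z\gets z+\textsc{LocateAndEstimate}(x-z,k,\e,R,\gamma)$
\State $k\gets\lfloor\gamma k\rfloor$,\quad $R\gets R/\gamma$,\quad $\gamma\gets\gamma^{21/20}$
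\EndWhile
\State {\bf return} $z$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{One round}\label{alg:round}
\begin{algorithmic}[1]
\Procedure{LocateAndEstimate}{$x,k,\e,R,\gamma$}
\State $b\gets$ least power of $2$ with $B=b^d\ge\gamma^{-7}k(1+1/\e)$,\quad
$\rho\gets e^{\e/3}/\gamma$,\quad $L\gets\emptyset$
\State Draw $\Sigma$ and $a_0$, and take the snapshot $(\Sigma,a_0)$
\For{$l=1$ to $d$}\Comment{$\sigma_l$ is row $l$ of $\Sigma$}
\State Draw the queries of Lemma~\ref{lm:search} for $w=1/(b\rho)$ and $\ell=\log(2N/k)$
\State For each query $\beta$ draw $a$, and take the snapshots $(\Sigma,a)$ and $(\Sigma,a+\beta\sigma_l)$
\EndFor
\For{$\theta$ in a grid of $O(B)$ points of $\T^d$ with spacing at most $\kappa_0/b$}
\State Repeat $\lceil\log\log\rho\rceil+1$ times: $\theta\gets\theta^+$ from
$\textsc{Measure}(\Sigma,a_0,\theta)$\label{ln:newton}
\State Answer each query by $\frac1{2\pi}\arg(\tilde x'/\tilde x)$, where $\tilde x$ and $\tilde x'$ are the
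values given by
\Statex \hspace{5em}$\textsc{Measure}(\Sigma,a,\theta)$ and $\textsc{Measure}(\Sigma,a+\beta\sigma_l,\theta)$
\State For each $l$, find $\alpha_l$ by Lemma~\ref{lm:search}, starting from coordinate $l$ of $\theta$
\State Add $\Sigma^{-1}(n\alpha)$ to $L$
\EndFor
\State Take $t_{\max}=\Theta(\log(B/k))$ snapshots $(\Sigma_t,a_t)$ with new hashings and shifts
\For{$f\in L$}\Comment{Medians of real and imaginary parts}
\State $\tilde x_f\gets$ median over $t$ of the value given by $\textsc{Measure}(\Sigma_t,a_t,\Sigma_tf/n)$
\EndFor
\State {\bf return} $H_{4k}(\tilde x)$\Comment{$\tilde x$ is zero outside $L$}
\EndProcedure
\Procedure{Measure}{$\Sigma,a,\theta$}
\State $c\gets$ the center closest to $\theta$
\State $(q_0,q_1)\gets\textsc{Fit}\big(i\mapsto v_c(i)\,\ee(-\ip{D\theta}i)\big)$
\State {\bf return} the value $\tilde x=q_0/G(\theta-c)$ and the point
$\theta^+=\theta+\frac1{2\pi b}\operatorname{Im}(q_1/q_0)$
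\EndProcedure
\end{algorithmic}
\end{algorithm}
A step that is undefined, such as a division by zero or an unsuccessful search, returns $0$. The sample
positions depend only on the random choices and on $n,d,k,C$.

The idea behind \textsc{Measure} is as follows. Suppose that $\theta$ is close to $\theta_f$. After the
bucket is shifted in frequency by $D\theta$, the contribution of $f$ varies slowly and is nearly affine.
\textsc{Fit} extracts this contribution. Its constant term gives the value $x_f\chi_f(a)$, and its slope
gives the offset $\theta_f-\theta$. Correcting $\theta$ by this offset squares the normalized error
$b|\theta-\theta_f|$, as in Newton's method. Once $\theta$ is accurate, the ratio of two measurements
reveals the phase $\chi_f(\beta\sigma_l)$, and such phases determine $f$.

\section{Isolated elements and main technical lemmas}\label{sec:isolated}

Fix a set $S\subseteq\Z_n^d$, which will contain the large coefficients. Our notion of isolation is
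algebraic. It depends on the positions of the elements of $S$ but not on their values.

\begin{definition}\label{def:isolated}
An element $f\in\Z_n^d$ is {\em isolated from $S$} under $\Sigma$ if for every center $c$ with
$|\theta_f-c|\le1/h$ there is a trigonometric polynomial $p$ of degree $2s$ such that
\[
\|p\|_\infty\le2,\qquad p(D\theta_f)=1,\qquad
p(D\theta_{f'})=0\ \text{ for all }f'\in S\setminus\{f\}\text{ with $\theta_{f'}$ near }c.
\]
\end{definition}

We use the Fej\'er kernel $\Phi(\xi)=\prod_{l=1}^d\big|\frac1s\sum_{j=0}^{s-1}\ee(j\xi_l)\big|^2$. It
has degree less than $s$ and satisfies
\begin{equation}\label{eq:fejer}
\Phi(0)=1,\qquad\int_{\T^d}\Phi=s^{-d},\qquad0\le\Phi(\xi)\le\prod_{l=1}^d\min\{1,(2s|\xi_l|)^{-2}\}.
\end{equation}
In the next lemma nothing is assumed about the geometry of $Z$.

\begin{lemma}\label{lm:interp}
Let $X,Z\subset\T^d$ be finite, and suppose that distinct points of $X$ are at distance more than $4d/s$.
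For all but at most $3|Z|$ points $\xi\in X$ there is a trigonometric polynomial $p$ of degree $2s$ with
$\|p\|_\infty\le2$ and $p(\xi)=1$ that vanishes on $(X\setminus\{\xi\})\cup Z$.
\end{lemma}
\begin{proof}
Define unit vectors $\psi(\xi)=s^{-d}\big(\ee(\ip\xi{j-j'})\big)_{j,j'\in\{0,\dots,s-1\}^d}$. Then
$\psi(\xi')^*\psi(\xi)=\Phi(\xi-\xi')$. For any vector $\phi$, the function $\phi^*\psi(\cdot)$ is a
trigonometric polynomial of degree $s$ bounded by $\|\phi\|_2$.

Fix $\xi\in X$. For $\xi'\in X\setminus\{\xi\}$, represent $\xi'-\xi$ in $[-\frac12,\frac12)^d$ and round
$\frac s{4d}(\xi'-\xi)$ to a nearest point $t\in\Z^d$. By the separation, these points $t$ are distinct
and nonzero. Also $|\xi'_l-\xi_l|\ge2d|t_l|/s$ for every $l$. Hence \eqref{eq:fejer} gives
\[
\sum_{\xi'\in X\setminus\{\xi\}}\Phi(\xi'-\xi)\le\Big(1+2\sum_{j\ge1}(4dj)^{-2}\Big)^d-1\le e^{1/4}-1<\tfrac12 .
\]
So the Gram matrix $\Gamma$ of $\{\psi(\xi):\xi\in X\}$ has all its eigenvalues in $[\frac12,\frac32]$.
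For $\xi\in X$, let $\phi_1$ be the corresponding vector of the dual basis. It has
$\|\phi_1\|_2^2=(\Gamma^{-1})_{\xi\xi}\le2$. Thus $p_1=\phi_1^*\psi(\cdot)$ equals $1$ at $\xi$, vanishes
on $X\setminus\{\xi\}$, and is bounded by $\sqrt2$.

Let $\Pi$ be the orthogonal projection onto the span of $\psi(Z)$. Then
\[
\sum_{\xi\in X}\|\Pi\psi(\xi)\|_2^2=\operatorname{tr}\Big(\Pi\sum_{\xi\in X}\psi(\xi)\psi(\xi)^*\Big)
\le\|\Gamma\|\cdot\operatorname{rank}\Pi\le\tfrac32|Z| .
\]
So all but $3|Z|$ points $\xi\in X$ have $\|\Pi\psi(\xi)\|_2^2\le\frac12$. For such a point let
$\phi_2=(\mathrm{Id}-\Pi)\psi(\xi)/\|(\mathrm{Id}-\Pi)\psi(\xi)\|_2^2$. Then $p_2=\phi_2^*\psi(\cdot)$
equals $1$ at $\xi$, vanishes on $Z$, and is bounded by $\sqrt2$. Take $p=p_1p_2$.
\end{proof}

\begin{lemma}\label{lm:isolated}
Let $S,U\subseteq\Z_n^d$ have at most $k$ elements each. Under a random hashing, the expected number of
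elements of $U$ that are not isolated from $S$ is $O(k^2/B)$.
\end{lemma}
\begin{proof}
Call $f\in S\cup U$ {\em crowded} if $|\theta_f-\theta_{f'}|\le4d/b$ for some other $f'\in S\cup U$. By
Lemma~\ref{lm:hash} the expected number of crowded elements is $O(k^2/B)$.

For a center $c$, consider the points $D\theta_f$ with $f\in S\cup U$ and $\theta_f$ near $c$. Let $Z$
consist of those with $f$ crowded, and $X$ of the others. By \eqref{eq:dilate} the points of $X$ are more
than $4d/s$ apart, so Lemma~\ref{lm:interp} applies. An element that is not crowded, and is not an
exception in Lemma~\ref{lm:interp} for any center, is isolated. Each point is near at most $8^d$ centers.
So the number of elements that are not isolated is at most $1+3\cdot8^d$ times the number of crowded ones.
\end{proof}

We now show that \textsc{Measure} behaves like hashing without leakage: the error for an isolated element
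is governed by the mass outside $S$.

\begin{lemma}\label{lm:measure}
There are constants $C_1\ge1$ and $0<\kappa_0\le1/(2C_1)$ with the following property. Suppose that
$\|x_{\Z_n^d\setminus S}\|_2\le E$, that $\|x\|_2\le RE$, and that snapshots are known with error at most
$E/B$ per entry. For every $f$ there is a function $\nu_f(\Sigma,a)\ge0$, which does not depend on these
errors, such that
\[
\expect_{\Sigma,a}\,\nu_f(\Sigma,a)^2\lesssim E^2/B
\]
and the following holds. If $f$ is isolated from $S$ under $\Sigma$, then for every $a$ and every $\theta$
with $\kappa=b|\theta-\theta_f|\le\kappa_0$, the outputs of $\textsc{Measure}(\Sigma,a,\theta)$ satisfy
\begin{enumerate}
\item $|\tilde x-x_f\chi_f(a)|\le C_1(\kappa|x_f|+\nu_f)$;
\item $b|\theta^+-\theta_f|\le C_1\max\{\kappa^2,\nu_f/|x_f|\}$, provided that $\nu_f\le\kappa_0|x_f|$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f$ is not isolated, put $\nu_f=0$. Otherwise let $c$ be one of the at most $3^d$ centers with
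$|\theta_f-c|\le1/h$, and take $p$ from Definition~\ref{def:isolated}. Let
\[
P(\xi)=p(\xi)\,\Phi(\xi-D\theta_f)^d ,
\]
and let $u^c\in\CC^{Q_r}$ be its coefficient vector, which does not depend on $a$. Then $P(D\theta_f)=1$,
and $\|u^c\|_2^2=\int|P|^2\le4s^{-d}$ by \eqref{eq:fejer}. Let $v'_c$ be the exact bucket \eqref{eq:bucket}
with the term of $f$ removed. Using exact buckets, define
\[
\nu_f(\Sigma,a)=\frac E{\sqrt B}+\max_c\Big(\|u^c\star v'_c\|_{(2r)}+2^{-J/2}\|v_c\|_{(3r)}\Big).
\]

{\em The second moment.} By orthogonality of characters, $\expect_a\|v_c\|_{(3r)}^2\le\|x\|_2^2\le R^2E^2$.
Since $2^J\ge R^2B$, the last term contributes $O(E^2/B)$. In the same way,
\begin{equation}\label{eq:leak}
\expect_a\|u^c\star v'_c\|_{(2r)}^2=\sum_{f'\ne f}|x_{f'}|^2\,G(\theta_{f'}-c)^2\,|P(D\theta_{f'})|^2 .
\end{equation}
Put $\omega_{f'}=\min\{1,(b|\theta_{f'}-\theta_f|)^{-2d}\}$. There are three kinds of terms.
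\begin{itemize}
\item If $\theta_{f'}$ is near $c$ and $f'\in S$, then $P(D\theta_{f'})=0$.
\item If $\theta_{f'}$ is near $c$ and $f'\notin S$, then $|P(D\theta_{f'})|^2\le4\omega_{f'}$ by
\eqref{eq:dilate} and \eqref{eq:fejer}.
\item If $\theta_{f'}$ is not near $c$, then $h=b/F$ and $t=h|\theta_{f'}-c|\ge4$. We have
$b|\theta_{f'}-\theta_f|\le2Ft$, so Lemma~\ref{lm:filter} and $F\ge d$ give
\[
G(\theta_{f'}-c)^2/\omega_{f'}\le t^{-2F}(2Ft)^{2d}\le(8F)^{2d}16^{-F}\lesssim4^{-F}\le R^{-2}.
\]
\end{itemize}
Since $|P|\le2$ and $G\le1$, the sum \eqref{eq:leak} is at most a constant times
\[
\sum_{f'\notin S\cup\{f\}}|x_{f'}|^2\omega_{f'}+R^{-2}\sum_{f'\ne f}|x_{f'}|^2\omega_{f'}.
\]
This bound involves neither $p$ nor $c$. By Lemma~\ref{lm:hash} its expectation over $\Sigma$ is $O(E^2/B)$.

{\em The outputs.} The center $c$ used by \textsc{Measure} has $|\theta_f-c|\le\frac1{2h}+\frac\kappa b\le\frac1h$.
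Represent $\theta_f-\theta$ by its shortest vector in $\R^d$. The input to \textsc{Fit} has the form
$A\,\ee(\ip\xi i)+v'(i)$, where
\[
A=x_f\chi_f(a)G(\theta_f-c),\qquad s\xi=b(\theta_f-\theta),\qquad
v'(i)=v'_c(i)\,\ee(-\ip{D\theta}i)+O(E/\sqrt B).
\]
Since $\|u^c\|_1\lesssim1$, we have $P(D\theta)=1+O(\kappa)$, so $|P(D\theta)|\ge\frac12$ when $\kappa_0$ is
small. Hence $u_j=u^c_j\,\ee(\ip{D\theta}j)/P(D\theta)$ is a filter of cost at most $16$, and
$\|u\star v'\|_{(2r)}\le2\|u^c\star v'_c\|_{(2r)}+O(E/\sqrt B)$. So Lemma~\ref{lm:fit} applies with
$\nu=O(\nu_f)$.

Both $G(\theta-c)$ and $G(\theta_f-c)$ lie in $[2^{-d},1]$. They differ by $O(\kappa)$, by Bernstein's
inequality for trigonometric polynomials. This gives claim 1. If also $\nu_f\le\kappa_0|x_f|$ and
$\kappa_0$ is small, then $|q_0|\ge|A|/2$. Therefore
$\|q_1/q_0-2\pi\ii s\xi\|_\infty\lesssim\kappa^2+\nu_f/|x_f|$, which gives claim 2. Decreasing $\kappa_0$
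does not affect $C_1$, so we may take $\kappa_0\le1/(2C_1)$.
\end{proof}

\section{Main result}\label{sec:main}

Lemma~\ref{lm:round} shows that one round reduces the sparsity of the residual, and Lemma~\ref{lm:pass}
shows that a pass reduces it to zero. The theorem follows by combining passes. In both lemmas we assume
that snapshots with $B=b^d$ are known with error at most $E/B$ per entry.

\begin{lemma}\label{lm:round}
Let $x$ be $(k,E,R)$-bounded, with $1\le k\le\min\{1,\e\}N$, and let $\gamma\le\gamma_0$. With probability
at least $1-\gamma$, the output $z$ of $\textsc{LocateAndEstimate}(x,k,\e,R,\gamma)$ is such that $x-z$ is
$(\lfloor\gamma k\rfloor,e^\e E,R/\gamma)$-bounded. The procedure takes $O(\log(2N/\gamma))$ snapshots and
$O(\gamma^{-8}m(k,\e))$ samples.
\end{lemma}
\begin{proof}
Let $S$ index the $k$ largest entries of $x$. Put $\eta^2=\e e^\e E^2/(30k)$, and call $f\in S$ {\em heavy}
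if $|x_f|\ge\eta$. By the choice of $B$ and $\rho$,
\begin{equation}\label{eq:snr}
k/B\le\gamma^7\qquad\text{and}\qquad\gamma^{-3}E^2/B\le30\gamma\rho^{-3}\eta^2 .
\end{equation}
No hidden constant below depends on $\gamma_0$, which we take sufficiently small. Recall that
$\rho\ge1/\gamma_0$.

{\em Location.} Call a heavy $f$ {\em good} if it is isolated from $S$ under $\Sigma$, and both
$\nu_f(\Sigma,a_0)^2$ and $\expect_a\nu_f(\Sigma,a)^2$ are at most $\gamma^{-3}E^2/B$. By
Lemma~\ref{lm:isolated}, Lemma~\ref{lm:measure} and Markov's inequality, the expected number of heavy
elements that are not good is $O(\gamma^3k)$.

Fix $\Sigma$, $a_0$ and a good $f$, and consider the grid point closest to $\theta_f$. Let $\kappa^{(i)}$
be the value of $b|\theta-\theta_f|$ after $i$ iterations of line~\ref{ln:newton}. Put
$\zeta=C_1\nu_f(\Sigma,a_0)/|x_f|$. By \eqref{eq:snr}, $\zeta\le\rho^{-3/2}\le\kappa_0$. We have
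$\kappa^{(0)}\le\kappa_0$. As long as $\kappa^{(i)}\le\kappa_0$, Lemma~\ref{lm:measure} gives
$\kappa^{(i+1)}\le\max\{C_1(\kappa^{(i)})^2,\zeta\}$. By induction, $\kappa^{(i)}\le\kappa_0$ and
$\kappa^{(i)}\le\max\{2^{-2^i}/C_1,\zeta\}$ for all $i$. The final $\theta$ therefore has
$b|\theta-\theta_f|\le\rho^{-3/2}$. In particular it is within $w=1/(b\rho)$ of $\theta_f$.

Call the answer to a query $\beta$ reliable if $\nu_f\le\gamma^{1/4}|x_f|/\rho$ for both of its snapshots.
Given $\beta$, each of the two shifts is uniform. By \eqref{eq:snr} and Markov's inequality, the answer is
unreliable with probability at most $60\gamma^{1/2}/\rho\le1/\rho$. Different queries use independent
shifts. For a reliable answer, Lemma~\ref{lm:measure} shows that $\tilde x$ and $\tilde x'$ approximate
$x_f\chi_f(a)$ and $x_f\chi_f(a)\chi_f(\beta\sigma_l)$ with relative error at most
$C_1(\rho^{-3/2}+\gamma^{1/4}/\rho)\le1/\rho$. Since $\chi_f(\beta\sigma_l)=\ee(\beta(\theta_f)_l)$, the
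answer is within $1/\rho$ of $\beta(\theta_f)_l$.

So the answers have quality $\rho$. Also $2nw\le\max\{1,N/B\}\le2N/k$. By Lemma~\ref{lm:search}, $f$ is
added to $L$ with probability at least $1-d\gamma^3$. In total, the expected number of heavy elements
outside $L$ is $O(\gamma^3k)$.

{\em Estimation.} Let $X$ be the set of all $f\in\Z_n^d$ that fail to be isolated from $S$ with probability
more than $1/10$. Take $U\subseteq X$ of size $\min\{|X|,k\}$. Lemma~\ref{lm:isolated} gives
$|U|\lesssim k^2/B\le\gamma^7k$. Hence $|U|<k$, so $U=X$ and $|X|\lesssim\gamma^7k$.

Condition on $L$, which has $O(B)$ elements, and let $f\in L\setminus X$. By Lemma~\ref{lm:measure} with
$\kappa=0$, each of its estimates is within $O(E/\sqrt B)\le\eta/2$ of $x_f\chi_f(a_t)$ with probability at
least $4/5$. Here and in Algorithm~\ref{alg:round}, the value from snapshot $t$ is multiplied by the known
phase $\overline{\chi_f(a_t)}$ before the median is taken. By the Chernoff bound and the choice of
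$t_{\max}$, we have $|\tilde x_f-x_f|\le\eta$ except with probability $(k/B)^2$.

Let $\mathcal B$ consist of the heavy elements outside $L$ and the elements $f\in L$ with
$|\tilde x_f-x_f|>\eta$. We have shown that $\expect|\mathcal B|\lesssim\gamma^3k$. So
$|\mathcal B|\le\lfloor\gamma k\rfloor$ except with probability $O(\gamma^2)$.

{\em Selection.} Assume this bound on $|\mathcal B|$. We argue as in \cite{PW11}. Let $T\subseteq L$ be the
set of $\min\{4k,|L|\}$ positions kept by $H_{4k}$. Then
\[
\sum_{f\notin\mathcal B}|x_f-z_f|^2\le4k\eta^2+E^2+
\Big(\|x_{S\setminus(T\cup\mathcal B)}\|_2^2-\|x_{T\setminus(S\cup\mathcal B)}\|_2^2\Big).
\]
Let $\mu=\|x_{S\setminus(T\cup\mathcal B)}\|_\infty$. If $\mu\le7\eta$, the bracket is at most $49k\eta^2$.
Otherwise an element attaining $\mu$ is heavy, lies in $L\setminus T$, and has an estimate of magnitude at
least $\mu-\eta$. Then $|T|=4k$, and each of the at least $2k$ elements of $T\setminus(S\cup\mathcal B)$ has
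$|x_f|\ge\mu-2\eta\ge\mu/\sqrt2$. In this case the bracket is at most $0$. In both cases
\[
\err_{\lfloor\gamma k\rfloor}(x-z)^2\le E^2+53k\eta^2\le(1+2\e e^\e)E^2\le e^{2\e}E^2 .
\]

{\em Norm of the residual.} Every element is isolated from the empty set, with $p=1$. Apply
Lemma~\ref{lm:measure} with $\emptyset$ in place of $S$ and $RE$ in place of $E$. It shows that every single
estimate of every $f\in L$ has mean squared error $O(R^2E^2/B)$. The squared error of the median is at most
twice the average of the squared errors. So
\[
\expect\|x-z\|_2^2\le\|x\|_2^2+\expect\sum_{f\in L}|\tilde x_f-x_f|^2\lesssim R^2E^2 ,
\]
and $\|x-z\|_2\le RE/\gamma$ except with probability $O(\gamma^2)$. The total failure probability is
$O(\gamma^2)\le\gamma$.

{\em Samples.} Let $\ell=\log(2N/k)$. The number of snapshots is
\[
O\big(1+\ell/\log\rho+\log(B/k)\big)=O\big(\ell/(1+\e)+\log(1/\gamma)+\log(1+1/\e)\big).
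\]
The last term is at most $1$ if $\e\ge1$. If $\e<1$ it is at most $\ell$, because $k\le\e N$. Each snapshot
has $O(\gamma^{-7}k(1+1/\e))$ samples, and $(1+1/\e)/(1+\e)=1/\e$. Both bounds follow.
\end{proof}

\begin{lemma}\label{lm:pass}
Let $x$ be $(k,E,R)$-bounded, with $2\le2k\le\min\{1,\e\}N$, and let $\gamma\le\gamma_0$. Then
$\textsc{Pass}(x,k,\e,R,\gamma)$ returns an $8k$-sparse $z$, and $\|x-z\|_2\le e^\e E$ with probability at
least $1-2\gamma$. There are $O(\log\log4k)$ rounds. Their parameters $(k_j,\e_j,R_j,\delta_j)$,
$j=0,1,\dots$, satisfy $\delta_j\ge\gamma/k$, $R_j\le R\min\{k,\delta_j^{-20}\}$ and
\begin{equation}\label{eq:sum}
\sum_j\delta_j^{-9}\,m(k_j,\e_j)\lesssim\gamma^{-10}\,m(k,\e).
\end{equation}
\end{lemma}
\begin{proof}
We have $\e_j=2^{-j-1}\e$ and $\delta_j=\gamma^{(21/20)^j}$, so
$\prod_{i<j}\delta_i=(\delta_j/\gamma)^{20}$. Hence, in every round that is executed,
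\[
1\le k_j\le(\delta_j/\gamma)^{20}k\qquad\text{and}\qquad R_j=(\gamma/\delta_j)^{20}R .
\]
This gives the bounds on $\delta_j$, on $R_j$ and on the number of rounds. Since $k_j\le2^{-j}k$, we have
$k_j\le\min\{1,\e_j\}N$, and $z$ has at most $\sum_j4k_j\le8k$ nonzero entries.

Each round uses new randomness, so Lemma~\ref{lm:round} applies to the rounds in turn. Since
$\gamma\le2^{-20}$, the failure probabilities add up to at most $\sum_j\gamma^{1+j/20}\le2\gamma$. If no
round fails, then at the end $\|x-z\|_2=\err_0(x-z)\le\exp(\sum_j\e_j)E\le e^\e E$.

Finally, $k_j\log(2N/k_j)=k_j\log(2N/k)+k_j\log(k/k_j)\lesssim\sqrt{k_j/k}\cdot k\log(2N/k)$. Therefore
$m(k_j,\e_j)\lesssim2^j(\delta_j/\gamma)^{10}m(k,\e)$. This implies \eqref{eq:sum}, because
$\sum_j2^j\delta_j=O(1)$.
\end{proof}

\begin{theorem}\label{thm:main}
Fix $d\ge1$ and $\tau\in(0,1)$. Let $n$ be a prime power, $N=n^d$, $1\le k\le N$, $C>1$ and $R^*\ge2$. Put
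$m=k+k\log(2N/k)/\ln C$. There is a randomized algorithm that takes $O(m)$ non-adaptive samples of $\hat x$
and, for every $x\in\CC^N$, returns a $17k$-sparse $z$ such that with probability at least $9/10$
\[
\|x-z\|_2\le C\cdot\max\{\err_k(x),\ \|x\|_2/R^*\}.
\]
It runs in time $O(m\log^{O(d)}(NR^*))$. For $d=1$ it computes DFTs of total length $O(m)$ and performs
\[
O\big((1+1/\ln C)\,k\log^{1+\tau}(NR^*)\big)
\]
further operations.
\end{theorem}
\begin{proof}
We analyze Algorithm~\ref{alg:main}. Note that $m(k,\e)\le2m$ and $1+1/\e\le2(1+1/\ln C)$. If the algorithm
stops in line~\ref{ln:dense}, then $N\le4k(1+1/\e)$ and all claims hold. If $x=0$, every estimate is $0$.
So assume that neither case occurs, and let $E=\max\{\err_k(x),\|x\|_2/R^*\}$. Let $\e^{(i)}$ and $R^{(i)}$
be the parameters of pass $i$. Thus $\e^{(0)}=\e$, and $\e^{(i)}=2^i\bar\e\le2\ell$ for $1\le i\le I$. Since
$\ell\ge3$, we also have $\e^{(I)}\ge\ell$, even when $I=0$.

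{\em Correctness.} We claim that $x-z$ is $(2k,E,R^{(i)})$-bounded at the start of pass $i$, unless an
earlier round has failed. The vector $z$ is $k$-sparse, so $\err_{2k}(x-z)\le\err_k(x)\le E$. The bound on
the norm holds for $i=I$ by the definition of $E$. If it holds for pass $i\ge1$, then Lemma~\ref{lm:pass}
yields an approximation $z'$ with $\|x-z'\|_2\le\exp(\e^{(i)})E$. Consequently
\[
\|x-H_k(z')\|_2\le\|x-z'\|_2+\|z'-H_k(x)\|_2\le2\|x-z'\|_2+E\le3\exp(\e^{(i)})E=R^{(i-1)}E .
\]
This proves the claim. The last pass then gives a $17k$-sparse output with error at most $e^\e E\le CE$.
The failure probability is at most $\sum_i2\gamma_0/(i+1)^2<1/10$.

It remains to justify the accuracy of the snapshots. By Lemma~\ref{lm:pass}, the parameters $R$, $\rho$ and
$B$ are $2^{O(W)}$ in every round. Until a round fails, the current approximation $z$ therefore satisfies
$\|z\|_1\le\sqrt N(\|x\|_2+\|x-z\|_2)\le2^{O(W)}E$. So Lemma~\ref{lm:nufft} with $q=O(W)$ gives error at
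most $E/B$.

{\em Samples.} By Lemma~\ref{lm:round} and \eqref{eq:sum}, pass $i$ takes $O((i+1)^{20}m(2k,\e^{(i)}))$
samples. For $i=0$ this is $O(m)$. For $i\ge1$ we have $m(2k,\e^{(i)})\lesssim k\ell/(2^i\bar\e)\lesssim2^{-i}m$.
The sum over all passes is $O(m)$.

{\em Time.} Every snapshot needs DFTs of total size $O(B)$ for the subtraction and the buckets, and every
round needs one more for $G$. Their total size is $O(m)$.

Let $d=1$, and count the remaining operations. There are $O(\log^2W)$ rounds, with $O(W)$ snapshots each.
By Lemma~\ref{lm:nufft}, all subtractions cost $O(kW\log^4W+m\log^2W)$, where $m\lesssim k(1+1/\e)W$.

Now consider round $j$ of pass $i$. Each snapshot is used in $O(B\log W)$ calls to \textsc{Measure}, and
each call costs $O(\log R_j\cdot\log^3W)$ by Lemmas~\ref{lm:filter} and~\ref{lm:fit}. Forming the buckets
costs $O(B\log R_j)$ per snapshot, and the searches cost $O(BW^\tau)$ per snapshot. Medians and selections
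take linear time. So the round spends $O(W^\tau\log R_j)$ operations per sample, plus $O(W)$ to invert
$\Sigma$. Since $\log R_j\lesssim\delta_j^{-1}\log R^{(i)}$, inequality \eqref{eq:sum} bounds the
per-sample costs of pass $i$ by
\[
O\big((i+1)^{20}\,W^\tau\cdot m(2k,\e^{(i)})\log R^{(i)}\big).
\]
For $i=I$ we have $m(2k,\e^{(I)})\lesssim k$ and $\log R^{(I)}\le W$. For $i<I$ we have
$\log R^{(i)}\lesssim2^i\bar\e$, and so $m(2k,\e^{(i)})\log R^{(i)}\lesssim k\ell(1+1/\e)$. Since
$I\lesssim\log W$, the total is $O(k(1+1/\e)W^{1+2\tau})$. Running the algorithm with $\tau/2$ in place of
$\tau$ gives the stated bound.

For general $d$, the same steps cost $W^{O(d)}$ operations per sample and $kW^{O(d)}$ per snapshot.
\end{proof}

\section{Lower bound}\label{sec:lower}

For non-adaptive linear measurements, the bound $\Omega(k\log(N/k)/\log C)$ is due to \cite{DIPW10,PW12}.
For adaptive Fourier sampling and constant $C$, \cite{HIKP12} proves $\Omega(k\log(N/k)/\log\log N)$. The
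packing argument behind these results also covers adaptive sampling in the whole range of parameters, once
the hard signals are clipped and rounded.

\begin{theorem}\label{thm:lower}
Let $C\ge2$ and $R^*\ge100C$. An algorithm, possibly adaptive, that achieves \eqref{eq:guarantee} with
probability $9/10$ for every $x$ takes $\Omega(k+k\log(2N/k)/\log C)$ samples in the worst case.
\end{theorem}
\begin{proof}
Suppose that the algorithm takes at most $m$ samples. For each input distribution below we may fix its
random bits.

First let $x$ be a standard complex Gaussian vector on a fixed support of size $k$, and suppose $m<k/2$.
Given the answers, $x$ is a standard Gaussian on an affine subspace of dimension $k'>k/2$. It lies within
distance $\sqrt{k/1000}$ of the output with probability at most $(k/1000)^{k'}/k'!<1/100$. Success requires
$\|x-z\|_2\le\|x\|_2/100$, and $\|x\|_2^2\le10k$ with probability at least $9/10$. So the algorithm succeeds
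with probability at most $0.11$. Hence $m\ge k/2$, which proves the theorem when $N<16k$.

Now let $q=\lfloor N/k\rfloor\ge16$. By the Gilbert--Varshamov bound there is a $q$-ary code of length $k$
and distance at least $k/2$ with at least $q^k/(2^kq^{k/2})\ge q^{k/4}$ words. This gives that many supports
of size $k$ whose pairwise symmetric differences have size at least $k$. With random signs on a support,
$\expect|y(t)|^4\le3k^2$ for every $t$. So each support carries a $\pm1$ vector $x$ for which the mean of
$|y(t)|^4$ over $t$ is at most $3k^2$. These vectors are at least $\sqrt k$ apart.

Let $A=10C$. Replace $y(t)$ by $0$ if $|y(t)|>A\sqrt k$, and otherwise round it to the lattice
$\frac{\sqrt k}A(\Z+\ii\Z)$. By Parseval's identity the resulting signal $x'$ has
$\|x'-x\|_2^2\le3k/A^2+k/A^2$. So $\err_k(x')$ and $\|x'\|_2/R^*$ are both at most $\sqrt k/(5C)$. A
successful output on $x'$ is therefore within $0.3\sqrt k$ of $x$, and it determines $x$. The samples of the
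signals $x'$ take only $O(A^4)$ values, so the algorithm has at most $O(A^4)^m$ possible outputs on them.
This number must be at least $0.9\,q^{k/4}$, which gives $m=\Omega(k\log q/\log C)$.
\end{proof}

\appendix
\section{Omitted proofs}\label{app}

We use two classical facts about exact arithmetic; see \cite{Pan01}.
\begin{itemize}
\item[(V)] Multiplying a vector by a $t\times t$ Vandermonde matrix or its transpose takes $O(t\log^2t)$
operations. So does solving the corresponding system, if the nodes are distinct.
\item[(T)] \cite{Mor80,BA80} Let $M$ be a positive definite $t\times t$ matrix, and let $Z$ be the lower
shift matrix. If $M-ZMZ^T$ is given as a sum of $O(1)$ matrices of rank one, then a linear system with
matrix $M$ can be solved in $O(t\log^2t)$ operations.
\end{itemize}

\begin{proofof}{Lemma~\ref{lm:hash}}
Let $q>1$ be the order of $f-f'$. Since $n$ is a prime power, $f-f'$ is $n/q$ times a vector with a unit
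coordinate, and such a vector extends to a basis. So the invertible matrices act transitively on the
elements of order $q$. Thus $\theta_f-\theta_{f'}$ is uniform among the points of order exactly $q$ in
$(\frac1q\Z/\Z)^d$, and there are at least $q^d/2$ of them. If $t<1/q$, none is within $t$ of $0$. Otherwise
at most $(2tq+1)^d\le(3tq)^d$ are. This proves the first claim. Summing over dyadic distances bounds the
expectation by $O\big(\sum_{j\ge0}(2^j/b)^d2^{-2dj}\big)=O(b^{-d})$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lm:nufft}}
We may assume that $q$ is an integer. Let $d=1$, $b'=10b$ and $c_f=z_f\chi_f(a)$. We need
$\sum_fc_f\ee(\theta_fj)$ for $|j|\le b'$. If $b'\le q$, split the support into groups of $2b'+1$ points and
apply (V) to each group.

Otherwise let $M=128b'$. Cover $[0,1)$ by $\lceil M/q\rceil$ disjoint half-open intervals of length $q/M$,
each containing $q$ nodes from $\frac1M\Z$. On each interval, interpolating $\theta\mapsto\ee(\theta j)$ at
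its nodes has error at most $2(2\pi b'q/M)^q/q!\le2\cdot7^{-q}$. We may therefore replace the points
$\theta_f$ in the interval by weights on its nodes that have the same moments $\sum_fc_f\theta_f^i$ for
$0\le i<q$. If the interval contains $k'$ points, (V) gives the moments and then the weights in
$O((k'+q)\log^2q)$ operations. A DFT of size $M$ applied to the weights gives all the sums.

For general $d$, increase $q$ by a constant, use the tensor product of the same interpolation rule with
$b'=(3d+7)b$, and compute the $q^d$ weights of each point directly.
\end{proofof}

\begin{proofof}{Lemma~\ref{lm:search}}
We keep an estimate $\tilde\alpha$ within $w$ of $\alpha$, and shrink $w$ by a fixed factor in each step.
When $w<1/(2n)$ we round. There are at most $\ell+1$ steps, and the queries of a step depend only on $w$.

{\em Case $\rho\ge\ell^{\tau/2}$.} Ask $\beta=\lfloor1/(4w)\rfloor$ a total of $q$ times. For an answer
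$\varphi$, take the representative of $\varphi-\beta\tilde\alpha$ in $[-\frac12,\frac12)$ and divide it by
$\beta$. If the answer is reliable, the result is within $1/(\beta\rho)\le8w/\rho$ of $\alpha-\tilde\alpha$.
Adding the median of the results to $\tilde\alpha$ shrinks $w$ by $\rho/8$, except with probability
$(4/\rho)^{q/2}$. Since $\ell\le\rho^{2/\tau}$, a constant $q$ makes the total failure probability at most
$\rho^{-3}$. There are $O(1+\ell/\log\rho)$ steps.

{\em Case $\rho<t=\ell^{\tau/2}$.} Let $M=\lceil t/w\rceil$, and ask $q$ uniform queries from
$\{0,\dots,M-1\}$. The candidates form a grid of spacing $1/(M\rho)$ in
$[\tilde\alpha-w,\tilde\alpha+w]$, so there are $O(t\rho)=O(\ell^\tau)$ of them. A candidate $\alpha'$
{\em agrees} with the answer $\varphi$ to $\beta$ if $|\beta\alpha'-\varphi|\le2/\rho$. We move to any
candidate that agrees with more than half of the answers.

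The candidate closest to $\alpha$ agrees with every reliable answer. Consider a candidate at distance
$\Delta>w/t$ from $\alpha$, so that $1/M\le\Delta\le2/\rho$. It agrees with a reliable answer only if
$\beta\Delta$ is within $3/\rho$ of an integer. The number of such $\beta$ is at most
\[
(M\Delta+2)\Big(\frac6{\rho\Delta}+1\Big)\le3M\Delta\cdot\frac8{\rho\Delta}=\frac{24M}\rho .
\]
So for each query, independently, an event of probability at most $25/\rho$ is necessary for agreement.
Hence the step shrinks $w$ by $t$, except with probability
$O(\ell^\tau)(100/\rho)^{q/2}=O(\ell^\tau\rho^{-q/4})$. Taking $q=O(\log\ell/\log\rho)$ makes the total
failure probability at most $\rho^{-3}$. There are $O(\ell/\log\ell)$ steps, and so $O(\ell/\log\rho)$ queries.
\end{proofof}

\begin{proofof}{Lemma~\ref{lm:filter}}
If $h=1$, take $G=1$. Otherwise $b=hF$. For $\xi\in\T$ let
\[
H(\xi)=\Big|\frac1h\sum_{j=0}^{h-1}\ee(j\xi)\Big|^{2F}\le(2h|\xi|)^{-2F}.
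\]
The degree of $H$ is less than $b$, so $\sum_{i\in\Z_b}H(\xi-i/b)$ is a constant $K\ge H(0)=1$. Put
\[
G_1(\xi)=\frac1K\sum_{|i|\le2F}H(\xi-i/b)\in[0,1],\qquad G(\xi)=\prod_{l=1}^dG_1(\xi_l).
\]
If $|\xi|\le1/h$, an omitted term has $|\xi-i/b|\ge(|i|-F)/b$, where $2F<|i|\le b/2$. Hence
\[
1-G_1(\xi)\le2\sum_{j>F}(2j/F)^{-2F}\le2F\cdot4^{-F}\le\tfrac12 .
\]
If $|\xi|\ge4/h$, each included term has $|\xi-i/b|\ge|\xi|/2$, so
$G_1(\xi)\le(4F+1)(h|\xi|)^{-2F}\le(h|\xi|)^{-F}$. Both properties of $G$ follow. A value of $H$ costs
$O(\log F)$ operations, by the formula for a geometric sum. The constant $K$ is computed once, and the
coefficients of $G_1$ are the DFT of its values at $2b$ equispaced points.
\end{proofof}

\begin{proofof}{the running time in Lemma~\ref{lm:fit}}
The binary search keeps a safe index and a larger unsafe index, so it needs no monotonicity, and it tries
$O(\log J)$ values of $\lambda$. Let $Y=(v(i+j))_{i\in Q_{2r},\,j\in Q_r}$, and let $\Pi$ be the orthogonal
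projection onto the affine functions on $Q_{2r}$. Then
\[
w_\lambda=\frac{M^{-1}\mathbf1}{\mathbf1^TM^{-1}\mathbf1},\qquad
M=\frac{Y^*Y-Y^*\Pi Y}{|Q_{2r}|}+\lambda s^d\,\mathrm{Id},
\]
and $M$ is positive definite. Forming $M$ and solving the system directly takes $O(s^{3d})$ operations.

For $d=1$, we have
\[
(Y^*Y)_{j+1,j'+1}-(Y^*Y)_{j,j'}=\overline{v(2r+1+j)}\,v(2r+1+j')-\overline{v(j-2r)}\,v(j'-2r).
\]
Together with the first row and column, this writes $Y^*Y-ZY^*YZ^T$ as a sum of four matrices of rank one.
Also $Y^*\Pi Y$ has rank at most $2$, and $\mathrm{Id}-ZZ^T$ has rank $1$. All the vectors involved, and
$w_\lambda\star v$, are computed by $O(1)$ convolutions of length $O(s)$. Now (T) gives $O(s\log^2s)$
operations for each $\lambda$.
\end{proofof}

\end{document}
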